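# The modified De Giorgi conjecture in every dimension, and the sharp-interface limit of fractional phase fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that phase fields with bounded Allen–Cahn energy and bounded diffuse Willmore energy converge to integral varifolds with square-integrable mean curvature. This holds in every dimension, for the Laplacian and for $(-\Delta)^s$ with $s>1/2$. For the Laplacian it proves the modified De Giorgi conjecture on the Willmore functional, previously known in dimensions two and three. For $1/2<s<1$ it gives the nonlocal Hutchinson–Tonegawa theorem and the $\Gamma$-limit with its sharp constant. The method also shows that limit energy measures of Allen–Cahn systems are rectifiable in every dimension.

## 1. Introduction

### Setting

Let $n\ge2$, $s\in(\frac12,1]$, and let $\Omega\subset\mathbb R^n$ be bounded and open. The potential $W\in C^3(\mathbb R)$ is even and nonnegative, vanishes exactly at $\pm1$, and satisfies $\inf_{|t|\ge1}W''>0$. Write $L=(-\Delta)^s$ and $L_\varepsilon=\varepsilon^{2s}L$. For $s<1$, let $\gamma_{n,s}|h|^{-n-2s}$ be the kernel of $L$ and set
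$$K[u](x)=\frac{\gamma_{n,s}}4\int\frac{|u(x+h)-u(x)|^2}{|h|^{n+2s}}\,dh,\qquad e_\varepsilon[u]=\varepsilon^{2s-1}K[u]+\frac{W(u)}\varepsilon,$$
$$\mathcal F_\varepsilon(u)=\varepsilon^{2s-1}\frac{\gamma_{n,s}}4\iint_{\mathbb R^{2n}\setminus(\Omega^c)^2}\frac{|u(x)-u(y)|^2}{|x-y|^{n+2s}}\,dx\,dy+\int_\Omega\frac{W(u)}\varepsilon .$$
For $s=1$, set $K[u]=\frac12|\nabla u|^2$ and $\mathcal F_\varepsilon=\int_\Omega e_\varepsilon$. The diffuse Willmore energy is
$$\mathcal W_\varepsilon(u)=\varepsilon^{-3}\int_\Omega\big(L_\varepsilon u+W'(u)\big)^2 .$$
Fix any $M\ge2$. We call $u:\mathbb R^n\to\mathbb R$ *admissible* if $u\in L^2(\Omega)\cap H^{2s}_{\rm loc}(\Omega)$ and $|u|\le M$ outside $\Omega$. No pointwise bound is imposed in $\Omega$, and for $s=1$ the exterior values play no role.

Let $w$ be the odd increasing solution of $Lw+W'(w)=0$ on $\mathbb R$ with $w(\pm\infty)=\pm1$. Put
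$$\sigma=\int_{\mathbb R}e_1[w],\qquad \kappa=\frac{\sigma^2}{\int_{\mathbb R}(w')^2},\qquad \chi_E=1_E-1_{E^c}.$$
For $s=1$ we have $\kappa=\sigma=\int_{-1}^1\sqrt{2W}$.

### Previous results

The functionals $\mathcal F_\varepsilon$ $\Gamma$-converge to a multiple of the perimeter [MM, SV].

For $s=1$, Hutchinson and Tonegawa [HT] proved that critical points with bounded energy converge to stationary integral varifolds. De Giorgi's conjecture [DG], as modified by Bellettini and Paolini [BP], says that $\mathcal F_\varepsilon+\mathcal W_\varepsilon$ $\Gamma$-converges at $C^2$ sets to $\sigma\int_{\partial E}(1+H^2)$. (The unmodified functional produces no curvature term [BFP].) The upper bound is in [BP]. Röger and Schätzle [RS] proved the lower bound for $n=2,3$; see also [NT] for $n=2$. In higher dimensions, integrality was known under stronger, supercritical bounds on the first variation; see [NW]. The conjecture for $n\ge4$ is listed as open in [CFI, CDFIV].

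For $s<\frac12$, critical points converge to nonlocal minimal surfaces [MSW]. For $s=\frac12$, Kumar [Ku] obtained a stationary rectifiable limit under an energy bound without the logarithmic normalization. For $\frac12<s<1$, the analogue of [HT] is posed as an open problem in [CFI, CDFIV].

Those two papers study a functional $\mathcal G_{s,\varepsilon}$. It equals $\mathcal W_\varepsilon$ for $s>\frac34$, $\mathcal W_\varepsilon/|\log\varepsilon|$ for $s=\frac34$, and $\varepsilon^{3-4s}\mathcal W_\varepsilon$ for $s<\frac34$. Chan, Freguglia and Inversi [CFI] proved a Willmore upper bound for $s\ge\frac34$. Chan, Dipierro, Freguglia, Inversi and Valdinoci [CDFIV] showed that there is no curvature term for $s<\frac34$. The lower bound for $\frac34\le s<1$ was left open in every dimension.

### New results

**Theorem A.** *Let $n\ge2$ and $s\in(\frac12,1]$. Let $\varepsilon\to0$ along a sequence, and let $u_\varepsilon$ be admissible with $\sup_\varepsilon(\mathcal F_\varepsilon+\mathcal W_\varepsilon)(u_\varepsilon)<\infty$. Then there are a set $E$ of finite perimeter in $\Omega$ and an integral $(n-1)$-varifold $V$ in $\Omega$ such that, along a subsequence,*
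$$u_\varepsilon\to\chi_E\ \text{ in }L^1(\Omega),\qquad e_\varepsilon[u_\varepsilon]\,dx\rightharpoonup\sigma\|V\|,\qquad |D1_E|\le\|V\|.$$
*Moreover, $V$ has generalized mean curvature $H_V\in L^2(\|V\|)$, and*
$$\kappa\int_\Omega|H_V|^2\,d\|V\|\le\liminf\mathcal W_\varepsilon(u_\varepsilon).$$
*In particular, if the $u_\varepsilon$ are critical points, then $V$ is a stationary integral varifold.*

**Theorem B.** *Let $n\ge2$ and $s\in(\frac12,1]$.*

*(i) Suppose that $E$ is open with $C^2$ boundary in $\Omega$, that the admissible functions $u_\varepsilon$ converge to $\chi_E$ in $L^1(\Omega)$, and that $\sup\mathcal F_\varepsilon(u_\varepsilon)<\infty$. Then*
$$\liminf\mathcal W_\varepsilon(u_\varepsilon)\ge\kappa\int_{\partial E\cap\Omega}H^2\,d\mathcal H^{n-1}.$$

*(ii) If $E\subset\mathbb R^n$ is a bounded open $C^2$ set with $\mathcal H^{n-1}(\partial E\cap\partial\Omega)=0$, then, in $L^1_{\rm loc}(\mathbb R^n)$,*
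$$\Gamma\text{-}\lim_{\varepsilon\to0}\,(\mathcal F_\varepsilon+\mathcal W_\varepsilon)(\chi_E)=\int_{\partial E\cap\Omega}(\sigma+\kappa H^2)\,d\mathcal H^{n-1}.$$

For $s=1$ this is the modified De Giorgi conjecture in all dimensions. For $s<1$ it has the following consequences.

- For $s>\frac34$, the lower bound asked for in [CDFIV] holds, with optimal constant $\kappa$. This constant is strictly smaller than the one in the upper bound of [CFI] (see §7).
- For $s=\frac34$, that lower bound fails, because $\mathcal G_{s,\varepsilon}\to0$ along our recovery sequences.
- For $\frac12<s\le\frac34$, the Willmore functional still appears if one keeps the normalization $\mathcal W_\varepsilon$.

We do not treat $s=\frac12$.

The density estimates in the proof do not use the maximum principle, so they also apply to systems.

**Theorem C.** *Let $W\in C^3(\mathbb R^{n'};[0,\infty))$ have finitely many zeros, all nondegenerate. Let $u_\varepsilon:\Omega\to\mathbb R^{n'}$ be uniformly bounded solutions of $\varepsilon^2\Delta u=DW(u)$ with bounded energy. Then every weak limit of $(\frac\varepsilon2|Du_\varepsilon|^2+\varepsilon^{-1}W(u_\varepsilon))\,dx$ is an $(n-1)$-rectifiable measure.*

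For $n=2$ this is part of a theorem of Bethuel [Be].

### Method

The proofs in [HT, RS] rest on Modica-type estimates for the discrepancy. We replace these with two steps.

1. We bound the density of the energy from above and below, at most points, by an entropy estimate along the heat flow (§4). This is a variant of an estimate of De Philippis, Gennaioli, Pigati and Rindler [DGPR, Lemma 3.2], and it uses the same mechanism. It applies because a suitable stress tensor has $n-1$ uniformly positive eigenvalues after averaging.
2. We record all blow-ups at scale $\varepsilon$ in a translation-invariant measure, in the spirit of [AM], and prove that this measure is carried by planar layers (§5). The proof combines a sliding estimate inspired by [Sa] with the mass transport principle [BLPS].

Integrality then follows from the argument of Allard's strong constancy lemma [Al2]; compare [DP].

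## 2. Preliminaries

Constants never depend on $\varepsilon$. They may depend on the energy bound and on the open sets and cutoffs involved. Put $\alpha=s-\frac12$. We write $O_1(\varepsilon^\alpha)$ for a function whose $L^1(U)$ norm is $O(\varepsilon^\alpha)$ for every $U\Subset\Omega$. For a convolution kernel or measure $k$, we write $k_\varepsilon$ for its mass-preserving dilation by $\varepsilon$. Eigenvalues are ordered as $\lambda_1\le\lambda_2\le\cdots$.

Fix $\delta_0\in(0,\frac14)$ and $c_0>0$ with $W''\ge c_0$ on $\{|t|\ge1-2\delta_0\}$. The profile $w$ exists, is $C^2$, and satisfies
$$0<w'(t)\le C(1+|t|)^{-1-2s}\tag{2.1}$$
by [CS, PSV]. The *layers* are the functions $w_{\nu,t}(x)=w(\nu\cdot x+t)$ with $\nu\in S^{n-1}$ and $t\in\mathbb R$. If $\beta$ is $1$-Lipschitz, splitting the integral in $K$ at $|h|=(1+|\beta(x)|)/2$ gives
$$e_1[w\circ\beta]\le C(1+|\beta|)^{-2s}.\tag{2.2}$$

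**The resolvent.** Fix $\Lambda>\max_{[-1,1]}W''$ and put $N(t)=\Lambda t-W'(t)$. On $[-1,1]$ the function $N$ is increasing and $|N|\le\Lambda$. The kernel of $(L+\Lambda)^{-1}$ is $G=\int_0^\infty e^{-\Lambda t}P_t\,dt$, where $P_t>0$ is the heat kernel of $L$. The standard bounds $|D^jP_t(x)|\le C_jt(t^{1/2s}+|x|)^{-n-2s-j}$, together with $1+\alpha<2s$, give
$$\begin{gathered}G>0,\qquad \textstyle\int G=\Lambda^{-1},\qquad |D^jG|\le C_j|x|^{-n-2s-j},\qquad|\nabla G|\le C|x|^{-n-2s},\\ \nabla G\in L^1,\qquad\|\nabla G(\cdot+h)-\nabla G\|_1\le C|h|^\alpha.\end{gathered}\tag{2.3}$$

**The stress tensor.** For $s=1$ put $p=W(u)/\varepsilon$ and $B=\varepsilon\nabla u\otimes\nabla u$. For $s<1$ let $J$ be the kernel of $(1-\Delta)^{-1}$, let $u^r=J_r*u$, and let $d\varpi=\frac{2\sin\pi s}{\pi}r^{-1-2s}dr$ on $(0,\infty)$. Then
$$y^s=\int\frac{r^2y}{1+r^2y}\,d\varpi(r)\quad(y\ge0),\qquad\text{hence}\qquad Lu=\int(u-u^r)\,d\varpi(r).\tag{2.4}$$
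Put
$$p=\frac{W(u)}\varepsilon+\frac{\varepsilon^{2s-1}}2\int(u-u^r)^2\,d\varpi,\qquad B=\varepsilon^{2s-1}\int r^2\,\nabla u^r\otimes\nabla u^r\,d\varpi.$$
In both cases define
$$T_\varepsilon[u]=\big(p+\tfrac12\operatorname{tr}B\big)I-B.\tag{2.5}$$

**Lemma 2.1.** *Let $u$ be admissible with finite $\mathcal F_\varepsilon+\mathcal W_\varepsilon$, and let $f=L_\varepsilon u+W'(u)$.*

1. *$|T_\varepsilon[u]-\varepsilon^{-1}W(u)I|\le C\varepsilon^{2s-1}K[u]$.*
2. *$\operatorname{div}T_\varepsilon[u]=\varepsilon^{-1}f\,\nabla u$ in $\Omega$.*
3. *$\lambda_2\big(\int\xi\,T_\varepsilon[u]\big)\ge\int\xi\,W(u)/\varepsilon$ for all $0\le\xi\in C_c(\Omega)$.*
4. *$\int_{\mathbb R}T_1[w_{\nu,t}](0)\,dt=\sigma(I-\nu\otimes\nu)$, and $\sigma=2s\int_{\mathbb R}K[w]$.*

*Proof.* Item 3 holds because the second largest eigenvalue of a nonnegative matrix is at most half its trace. The other items are classical for $s=1$, so let $s<1$.

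By Cauchy–Schwarz,
$$\big((u-u^r)^2+r^2|\nabla u^r|^2\big)(x)\le C\int(J+|\nabla J|)(h)\,|u(x-rh)-u(x)|^2\,dh.$$
The weight $J+|\nabla J|$ is radial, integrable and exponentially decaying. Integration in $d\varpi$ gives item 1.

Since $u-u^r=-r^2\Delta u^r$, smooth functions satisfy
$$(u-u^r)\nabla u=\operatorname{div}\Big[\tfrac12\big((u-u^r)^2+r^2|\nabla u^r|^2\big)I-r^2\nabla u^r\otimes\nabla u^r\Big].$$
Apply this to mollifications $u_j$ of $u$ and integrate in $d\varpi$. We have $Lu_j\to Lu$ and $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}(\Omega)$, and $K[u_j-u]\to0$ in $L^1_{\rm loc}(\Omega)$. So the identity passes to the limit. Also $\nabla W(u)=W'(u)\nabla u$, since $W'(u)\in L^2_{\rm loc}(\Omega)$. This proves item 2.

For a layer, $B=(\operatorname{tr}B)\,\nu\otimes\nu$ and $\operatorname{div}T_1=0$. Hence $p-\frac12\operatorname{tr}B$ is constant, and it vanishes by (2.2). Thus $T_1=(p+\frac12\operatorname{tr}B)(I-\nu\otimes\nu)$. Plancherel's theorem, with (2.4) and its derivative in $y$, gives
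$$\int_{\mathbb R}\big(p+\tfrac12\operatorname{tr}B\big)=\sigma,\qquad\int_{\mathbb R}\operatorname{tr}B=s\int|\xi|^{2s-2}|\widehat{w'}|^2=2s\int_{\mathbb R}K[w].$$
This proves item 4. ∎

**Lemma 2.2.** *Let $R\ge1$ and $\beta\in C^2(\mathbb R^n)$. Suppose that $|\nabla\beta|\le1$, $|D^2\beta|\le C_0/R$, and $|\nabla\beta|=1$ on $\{|\beta|\le R/C_0\}$. Then*
$$|L(w\circ\beta)+W'(w\circ\beta)|\le C/R.$$

*Proof.* For $s=1$ this is the chain rule. For $s<1$, the equation for $w$ gives, at each point $x$,
$$L(w\circ\beta)+|\nabla\beta|^{2s}W'(w\circ\beta)=-\gamma_{n,s}\int\frac{w(\beta(x+h))-w(\beta(x)+\nabla\beta(x)\cdot h)}{|h|^{n+2s}}\,dh.\tag{2.6}$$
Suppose $|\nabla\beta(x)|=1$. On the shell $r\le|h|\le2r$, the numerator is bounded in modulus by $w(t+c)-w(t-c)$, where $t=\beta(x)+\nabla\beta(x)\cdot h$ and $c=2C_0r^2/R$. This bound is at most $Cc$, and its integral over $t\in\mathbb R$ is $4c$. So the shell contributes at most
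$$CR^{-1}\min(r^{2-2s},r^{1-2s}),\tag{2.7}$$
which is summable over dyadic $r$.

Otherwise $|\beta(x)|>R/C_0$. Split the integral at $|h|=R/(2C_0)$. By (2.1), both the integral and $W'(w(\beta(x)))$ are $O(R^{-2s})$. ∎

## 3. Estimates at scale $\varepsilon$

Let $u=u_\varepsilon$ be as in Theorem A, and let $f=L_\varepsilon u+W'(u)$. Then $\|f\|_{L^2(\Omega)}^2\le C\varepsilon^3$, and $u$ is bounded in $L^2(\mathbb R^n)+L^\infty(\mathbb R^n)$. Write $d(t)=\big||t|-1\big|$.

**Lemma 3.1.** *For $U\Subset\Omega$ and $0<\delta<\delta_0$,*
$$\int_{U\cap\{|u|>1\}}W'(u)^2\le C\varepsilon^{2s},\qquad\limsup_{\varepsilon\to0}\frac1\varepsilon\int_{U\cap\{d(u)\le\delta\}}d(u)^2\le C\delta.$$

*Proof.* Let $g$ be bounded and Lipschitz with $g'\ge-\eta$, and let $\hat g(t)=\int_0^tg$. Then
$$g(a)(a-b)\ge\hat g(a)-\hat g(b)-\tfrac\eta2(a-b)^2.$$
Hence $g(u)Lu\ge L\hat g(u)-2\eta K[u]$ for smooth bounded $u$; for $s=1$ this is the chain rule. By mollification, the inequality holds for our $u$ as distributions in $\Omega$. Test it with a cutoff $\zeta$ equal to $1$ on $U$:
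$$\int\zeta\,g(u)W'(u)\le\int\zeta\,g(u)f-\varepsilon^{2s}\int\hat g(u)\,L\zeta+C\eta\varepsilon.\tag{3.1}$$

First let $g$ be $W'1_{\{|t|>1\}}$, truncated at heights $\pm j$. Then $\eta=0$, $gW'\ge g^2$ and $0\le\hat g\le W$. Since $L\zeta\in L^1\cap L^\infty$, we get $\int\zeta g(u)^2\le C\varepsilon^{2s}$. Let $j\to\infty$.

Next, as in [HT], let $g$ be odd, linear on $[0,1-\delta]$, equal to $t-1$ on $[1-\delta,1+\delta]$, and equal to $\delta$ beyond. Then we may take $\eta=2\delta$, and
$$gW'\ge c_0d^2\,1_{\{d\le\delta\}}-C\delta W.$$
The right side of (3.1) is at most $C(\varepsilon^{3/2}+\varepsilon^{2s}+\delta\varepsilon)$. This proves the second estimate. ∎

Let $\bar u$ be the truncation of $u$ to $[-1,1]$, and put
$$v=v_\varepsilon=G_\varepsilon*N(\bar u).$$
By (2.3), for a suitable $C_1$ every function $G*g$ with $|g|\le\Lambda$ belongs to
$$\mathcal X=\{\varphi\in C^1(\mathbb R^n):\ |\varphi|\le1,\ \|\nabla\varphi\|_{C^{0,\alpha}}\le C_1\}.$$
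In particular $\mathcal X$ contains the layers and the blow-ups $v^x_\varepsilon=v_\varepsilon(x+\varepsilon\,\cdot)$. The space $\mathcal X$ is compact in $C^1_{\rm loc}$, and $L^1_{\rm loc}$ induces the same topology on it.

**Lemma 3.2.** *For $U\Subset\Omega$,*
$$\|u-v\|_{L^2(U)}+\varepsilon\|\nabla(u-v)\|_{L^2(U)}\le C\varepsilon^s.\tag{3.2}$$
*The quantities $e_\varepsilon[u]$, $T_\varepsilon[u]$, $W(u)/\varepsilon$ and $\varepsilon|\nabla u|^2$ are bounded in $L^1_{\rm loc}(\Omega)$. Each changes by $O_1(\varepsilon^\alpha)$ when $u$ is replaced by $v$.*

*Proof.* The function $z=u-v$ solves
$$(L_\varepsilon+\Lambda)z=\varrho:=f+N(u)-N(\bar u)\quad\text{in }\Omega.$$
By Lemma 3.1, $\varrho=O(\varepsilon^s)$ in $L^2_{\rm loc}(\Omega)$. Let $\chi$ be a cutoff equal to $1$ near $0$ and supported in a small ball. Put $Y=(L_\varepsilon+\Lambda)((1-\chi)G_\varepsilon)$. Then
$$z=(\chi G_\varepsilon)*\varrho+Y*z\quad\text{on }U.$$
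By (2.3), $|Y|+|\nabla Y|\le C\varepsilon^{2s}(1+|x|)^{-n-2s}$. Young's inequality now gives (3.2).

Splitting the $h$-integral at $|h|=\varepsilon$ and at a small fixed radius, we deduce from (3.2) that $\int_UK[z]\le C$. So both $\varepsilon^{2s-1}K[z]$ and $\varepsilon|\nabla z|^2$ are $O_1(\varepsilon^{2\alpha})$.

Since $\int\nabla G=0$,
$$\varepsilon|\nabla v(x)|^2\le\frac C\varepsilon\int|\nabla G(h)|\,|\bar u(x-\varepsilon h)-\bar u(x)|^2\,dh.\tag{3.3}$$
For $s<1$ this is at most $Ce_\varepsilon[u](x)$, by (2.3). Thus $\varepsilon|\nabla u|^2$ is bounded in $L^1_{\rm loc}$ for every $s$. Cauchy–Schwarz and Lemma 2.1(1) now give the assertions for all the quadratic terms.

Finally, $\sqrt W$ is Lipschitz on $[-1,1]$, and $W\le C(W')^2$ outside this interval. Hence
$$|W(u)-W(v)|\le CW'(u)^2\,1_{\{|u|>1\}}+C|z|\big(\sqrt{W(u)}+|z|\big).$$
The integral of the right side over $U$ is $O(\varepsilon^{1+\alpha})$. ∎

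From now on put $T_\varepsilon=T_\varepsilon[u]$ and
$$m_\varepsilon=e_\varepsilon[u]+\varepsilon|\nabla u|^2+e_\varepsilon[v]+\varepsilon|\nabla v|^2,\qquad b=d(v)|\nabla v|+W(v)/\varepsilon.$$

**Lemma 3.3.** *There is a finite measure $k\ge0$ with $\int|h|^\alpha dk<\infty$ such that, for $U\Subset U'\Subset\Omega$,*
$$m_\varepsilon\le k_\varepsilon*(b\,1_{U'})+O_1(\varepsilon^\alpha)\quad\text{on }U.$$

*Proof.* By Lemma 3.2 it suffices to bound the terms involving $v$. For $a,a'\in[-1,1]$ we have $|a-a'|^2\le4|\int_a^{a'}d(t)\,dt|$. Therefore
$$\varepsilon^{-1}|v(x-\varepsilon h)-v(x)|^2\le4|h|\int_0^1b(x-t\varepsilon h)\,dt.\tag{3.4}$$
In (3.3), discard the region $|h|>r_0/\varepsilon$, for a small fixed $r_0$, and then replace $\bar u$ by $v$. Up to a constant factor, these steps cost $O_1(\varepsilon^{2\alpha})$. Now (3.4) gives the required bound for $\varepsilon|\nabla v|^2$. The measure is the image of $C|h||\nabla G(h)|\,dh\,dt$ under $(h,t)\mapsto th$. It has a finite $\alpha$-moment because $1+\alpha<2s$.

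For $s<1$ we also need to bound
$$\varepsilon^{2s-1}K[v](x)=\frac{\gamma_{n,s}}{4\varepsilon}\int\frac{|v(x-\varepsilon h)-v(x)|^2}{|h|^{n+2s}}\,dh.$$
The region $|h|\ge1$ is handled by (3.4) in the same way. The region $|h|\le1$ contributes at most
$$C\int_{B_1}\int_0^1|h|^{2-n-2s}\,\varepsilon|\nabla v(x-t\varepsilon h)|^2\,dt\,dh,$$
and here we insert the bound just proved. A Dirac mass in $k$ accounts for $W(v)/\varepsilon$. ∎

Define
$$\mathcal C_{R,\delta}=\{\varphi\in\mathcal X:\min_{\overline B_R}|\varphi|\le1-\delta\},\qquad A^{R,\delta}_\varepsilon=\{x:v^x_\varepsilon\in\mathcal C_{R,\delta}\}.$$
By the Lipschitz bound, $\int_{B_{R+1}}W(\varphi)\ge c_\delta$ on $\mathcal C_{R,\delta}$. Integration in $x$ gives
$$|A^{R,\delta}_\varepsilon\cap U|\le C_{R,\delta}\,\varepsilon.\tag{3.5}$$
On $\{d(v)<\delta\}$ we have $d(v)\le d(u)1_{\{d(u)\le2\delta\}}+|u-v|$. For small $\delta$, Lemmas 3.1 and 3.2 and Cauchy–Schwarz therefore give $\limsup\int_{U'\cap\{d(v)<\delta\}}b\le C\sqrt\delta$. By Lemma 3.3,
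$$\limsup_{\varepsilon\to0}\int_{U\setminus A_\varepsilon^{R,\delta}}m_\varepsilon\le C\big(\sqrt\delta+R^{-\alpha}\big).\tag{3.6}$$

Let $\Gamma_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$.

**Proposition 3.4.** *For every $\zeta\in C_c^\infty(\Omega)$ the following hold.*

*(H1) $|T_\varepsilon|\le Cm_\varepsilon$, and $m_\varepsilon+|\operatorname{div}T_\varepsilon|^2/m_\varepsilon$ is bounded in $L^1_{\rm loc}(\Omega)$.*

*(H2) For $\varepsilon^2\le t\le1$,*
$$\Gamma_t*(\zeta^2m_\varepsilon)\le C\lambda_2\big(\Gamma_t*(\zeta^2T_\varepsilon)\big)+\omega_t,\qquad\|\omega_t\|_{L^1(\mathbb R^n)}\le C(\varepsilon/\sqrt t)^\alpha.$$

*(H3) For every $\eta>0$ there are sets $A_\varepsilon$ with $\limsup\int_{A_\varepsilon^c}\zeta^2m_\varepsilon\le\eta$, whose $R\varepsilon$-neighbourhoods have measure $O(\varepsilon)$ for each fixed $R$.*

*Proof.* Lemma 2.1 gives (H1), since $|\operatorname{div}T_\varepsilon|^2/m_\varepsilon\le\varepsilon^{-3}f^2$. Property (H3) follows from (3.5) and (3.6), with $A_\varepsilon=A_\varepsilon^{R,\delta}\cap\operatorname{spt}\zeta$ for suitable $R$ and $\delta$.

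For (H2), we use
$$|\zeta^2(x)-\zeta^2(x-\varepsilon h)|\le C|\varepsilon h|^\alpha,\qquad\|\Gamma_t(\cdot-\varepsilon h)-\Gamma_t\|_1\le C(\varepsilon|h|/\sqrt t)^\alpha.$$
With Lemma 3.3, these give $\Gamma_t*(\zeta^2m_\varepsilon)\le C\,\Gamma_t*(\zeta^2b)$ up to an error of the stated size. For every $\eta>0$,
$$b\le\eta\,m_\varepsilon+C_\eta W(u)/\varepsilon+O_1(\varepsilon^\alpha).$$
Choose $\eta$ small, absorb the first term, and apply Lemma 2.1(3). ∎

## 4. Density bounds

This section uses only (H1)–(H3). We need a form of the entropy estimate of [DGPR] that controls the distribution of the density and allows the rank condition to fail on a small set. We give the full proof.

**Lemma 4.1.** *Let $0\le m\in L^1(\mathbb R^n)$ be nonzero with compact support. Let $T$ be a symmetric matrix field with $|T|\le C_0m$ and $\int(m+|\operatorname{div}T|^2/m)\le C_0$. Put*
$$\rho=\Gamma_t*m,\qquad A=(\Gamma_t*T)/\rho,\qquad z=\log(\sqrt t\,\rho).$$
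*Suppose that, for some $t_0\in(0,1]$,*
$$\int_{t_0}^1\int_{\{\lambda_2(A)<1/C_0\}}\rho\,dx\,\frac{dt}t\le C_0.\tag{4.1}$$
*Then for $t_0\le t_1\le t_2\le1$, $a\in\mathbb R$ and $\ell\ge1$,*
$$\int_{\{z\ge a+\ell\}}\rho\,dx\,\Big|_{t=t_1}\le\int_{\{z\ge a\}}\rho\,dx\,\Big|_{t=t_2}+\frac{C(n,C_0)}\ell.$$

*Proof.* For $t>0$, $\rho$ has Gaussian decay, while the derivatives of $z$ and $A$ grow at most polynomially. This justifies the integrations by parts below.

We have $|A|\le C_0$ and $(\partial_t-\Delta)(\rho|A|^2)=-2\rho|\nabla A|^2$. Also
$$A\nabla z=\frac{\Gamma_t*\operatorname{div}T}\rho-\operatorname{div}A,\qquad\int\frac{|\Gamma_t*\operatorname{div}T|^2}\rho\le\int\frac{|\operatorname{div}T|^2}m.$$
Together these give
$$\int_0^1\!\!\int\rho\,\big(|\nabla A|^2+|A\nabla z|^2\big)\,dx\,dt\le C.\tag{4.2}$$

Choose a smooth nondecreasing $\Phi$ with $1_{[a+\ell,\infty)}\le\Phi\le1_{[a,\infty)}$ and $\Phi'+|\Phi''|\le C/\ell$. Put $P=\rho\,\Phi'(z)\ge0$. The heat equation gives
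$$\frac d{dt}\int\rho\,\Phi(z)=\int P\Big(\Delta z+\frac1{2t}\Big).\tag{4.3}$$

Take a smooth $\chi:\mathbb R\to[0,1]$ with $\chi(0)=0$ and $\chi=1$ on $[1/C_0,\infty)$. Define $Q=\chi(A)$ by functional calculus. Then $|\nabla Q|\le C|\nabla A|$ and $|Q\nabla z|\le C|A\nabla z|$. Moreover $\operatorname{tr}(I-Q^2)\le1$ wherever $\lambda_2(A)\ge1/C_0$.

We also have $D^2z\ge-I/(2t)$, because $4t^2(D^2z+I/(2t))$ is the covariance matrix of the probability measure $\Gamma_t(x-y)m(y)\,dy/\rho$. If $X_j$ are the columns of $Q$, it follows that
$$\Delta z+\frac1{2t}\ge\sum_jD^2z(X_j,X_j)-\frac n{2t}1_{\{\lambda_2(A)<1/C_0\}}.\tag{4.4}$$

Put $\tilde P=t^{-1/2}\int_{-\infty}^ze^y\Phi'(y)\,dy$. Then $\nabla\tilde P=P\nabla z$ and $0\le\tilde P\le C\rho/\ell$. For $X=X_j$ we have
$$D^2z(X,X)=X\cdot\nabla(X\cdot\nabla z)-(\nabla_XX)\cdot\nabla z,\qquad\operatorname{div}(\nabla_XX)=\operatorname{tr}\big((DX)^2\big)+X\cdot\nabla\operatorname{div}X.$$
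Integrating by parts,
$$\begin{aligned}\int P\,D^2z(X,X)={}&-\int\rho\,(\Phi'+\Phi'')(z)\,(X\cdot\nabla z)^2-2\int P\,(X\cdot\nabla z)\operatorname{div}X\\&+\int\tilde P\,\big[\operatorname{tr}\big((DX)^2\big)-(\operatorname{div}X)^2\big].\end{aligned}$$
The modulus of the right side is at most $C\ell^{-1}\int\rho\,(|\nabla A|^2+|A\nabla z|^2)$. Integrate (4.3) from $t_1$ to $t_2$ and use (4.4), (4.2) and (4.1). ∎

**Proposition 4.2.** *Assume (H1)–(H3), and put $\mu_\varepsilon=\zeta^2m_\varepsilon\,dx$.*

*(a) For $\varepsilon\le r\le1$ and $\Theta\ge2$,*
$$\mu_\varepsilon\{x:\mu_\varepsilon(B_r(x))>\Theta r^{n-1}\}\le C/\log\Theta.$$

*(b) Every weak limit $\mu$ of $\mu_\varepsilon$ satisfies $\limsup_{r\to0}r^{1-n}\mu(B_r(x))>0$ for $\mu$-a.e. $x$.*

*Proof.* Apply Lemma 4.1 to $\zeta^2m_\varepsilon$ and $\zeta^2T_\varepsilon$, with $t_0=\varepsilon^2$. Property (H1) gives the first hypotheses. If $C_0$ is large, (H2) gives $\rho\le2\omega_t$ on $\{\lambda_2(A)<1/C_0\}$, and this implies (4.1).

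(a) Take $t=r^2$. If $\mu_\varepsilon(B_r(x))>\Theta r^{n-1}$, then $\sqrt t\,\rho\ge c\Theta$ on $B_r(x)$. This ball carries a fixed fraction of the mass of $\Gamma_t(\cdot-x)$. So the measure in (a) is at most $C\int_{\{\sqrt t\rho\ge c\Theta\}}\rho$. At time $1$ we have $\rho\le C$. Apply the lemma with $t_1=r^2$ and $t_2=1$.

(b) Put $D_\varepsilon(t,\theta)=\int_{\{\sqrt t\rho<\theta\}}\rho\,dx$. Since mass is conserved, the lemma gives
$$D_\varepsilon(t,e^{-\ell}\theta)\le D_\varepsilon(\varepsilon^2,\theta)+C/\ell.$$
Let $A_\varepsilon'$ be the $R\varepsilon$-neighbourhood of the set in (H3). Then
$$D_\varepsilon(\varepsilon^2,\theta)\le\theta\varepsilon^{-1}|A'_\varepsilon|+\mu_\varepsilon(A_\varepsilon^c)+C\int_{|h|\ge R}\Gamma_1.$$
Consequently, for each $\eta>0$ there is $\theta>0$ such that $\limsup_\varepsilon D_\varepsilon(t,\theta)\le\eta$ for every $t\in(0,1]$. By Fatou's lemma the same bound holds for $\mu$. That is,
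$$\iint1\big\{\sqrt t\,(\Gamma_t*\mu)(x+\sqrt t\,h)<\theta\big\}\,\Gamma_1(h)\,dh\,d\mu(x)\le\eta.$$
If $\mu(B_r(x))=o(r^{n-1})$, the indicator tends to $1$ as $t\to0$, for every $h$. So the set of such $x$ has measure at most $\eta$, and $\eta$ is arbitrary. ∎

## 5. Invariant measures on entire solutions

An *entire solution* is a function $\varphi\in\mathcal X$ with $\varphi=G*N(\varphi)$. Such a function is $C^2$ and solves $L\varphi+W'(\varphi)=0$. Write $\tau_y\varphi=\varphi(y+\cdot)$ and $t_*=w^{-1}(1-\delta_0)$.

**Lemma 5.1.** *There are constants $R_0$, $c>0$ and $C_\ell$ with the following property. Let $\varphi$ be an entire solution and $R\ge R_0$. Suppose that $|\varphi|>1-\delta_0$ in $B_R$, and that $|\varphi(x_0)|=1-\delta_0$ for some $x_0\in\partial B_R$. Then $B_{3R}$ contains a $1$-separated set of at least $cR^{n-1}$ points $x$, each admitting $\nu\in S^{n-1}$ and $|t|\le t_*$ with*
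$$\|\tau_x\varphi-w_{\nu,t}\|_{L^1(B_\ell)}\le C_\ell/R\qquad\text{for all }\ell\ge1.\tag{5.1}$$

*Proof.* By symmetry, assume $\varphi>1-\delta_0$ in $B_R$. Fix a smooth $1$-Lipschitz function $\psi$ with $\psi(x)=|x|$ for $|x|\ge\frac14$ and $0\le\psi\le\frac14$ elsewhere. For $y\in B_{R/8}$ and $r\in[R/2,2R]$ put
$$\beta(x)=r-R\,\psi\big((x-y)/R\big),\qquad\Psi=w\circ\beta.$$
Lemma 2.2 gives $|L\Psi+W'(\Psi)|\le C_2/R$. Let
$$z=\varphi-\Psi+\frac{2C_2}{c_0R}.$$
The lower limit of $z$ at infinity is positive. So if $\inf z\le0$, the infimum is attained at some point $x$, and there
$$0\le-Lz(x)\le W'(\varphi(x))-W'(\Psi(x))+C_2/R.\tag{5.2}$$
Since $\Psi(x)-\varphi(x)\ge2C_2/(c_0R)$, we cannot have $W''\ge c_0$ on all of $[\varphi(x),\Psi(x)]$. Thus
$$[\varphi(x),\Psi(x)]\cap(-1+2\delta_0,\,1-2\delta_0)\ne\emptyset.\tag{5.3}$$

For $r=R/2$, (5.3) is impossible, because $\varphi>1-\delta_0$ in $B_R$ and $\Psi\le w(-3R/8)<-1+\delta_0$ outside $B_R$. So $\inf z>0$ in this case. For $r=2R$ we have $z(x_0)<0$. Hence, for some intermediate $r$, we have $z\ge0$ with equality at a point $x=x(y)$.

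By (5.3), the number $t(y)=\beta(x)$ satisfies $|t(y)|\le t_*$. In particular $R/3\le|x-y|\le5R/2$, and
$$\nu(y):=\nabla\beta(x)=\frac{y-x}{|y-x|}.$$

If $s<1$, (5.2) gives $\int z(x+h)|h|^{-n-2s}dh\le C/R$. If $s=1$, then $|\Delta z|\le Cz+C/R$, and Harnack's inequality applies. In both cases $\|z\|_{L^1(B_\ell(x))}\le C_\ell/R$. Taylor expansion of $\beta$ now gives (5.1) at $x(y)$.

It remains to count the contact points. Suppose $|x(y)-x(y')|\le1$. By (5.1), the two corresponding layers differ by $O(1/R)$ in $L^1(B_1(x(y)))$. Since $w'\ge c$ on $[-t_*-2,t_*+2]$, so do their affine arguments. Hence $|\nu(y)-\nu(y')|\le C/R$. It follows that $y'$ lies within distance $C$ of the segment $x(y)+[0,3R]\,\nu(y)$, and so in a tube of volume at most $CR$.

Take a maximal $1$-separated set of contact points. Its tubes cover $B_{R/8}$, so it has at least $cR^{n-1}$ elements. ∎

Let $\mathcal K=\{w_{\nu,t}:\nu\in S^{n-1},\ |t|\le t_*+1\}$. This is a compact subset of the locally compact space $\mathcal X^*=\mathcal X\setminus\{\pm1\}$.

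**Lemma 5.2.** *There is $c_*>0$ with the following property. Given $\Theta$ and an open neighbourhood $\mathcal N$ of $\mathcal K$, for all sufficiently large $R$, every entire solution with $|\varphi(0)|\le1-\delta_0$ and $\int_{B_{2R}}W(\varphi)\le\Theta R^{n-1}$ satisfies*
$$|\{y\in B_{5R}:\tau_y\varphi\in\mathcal N\}|\ge c_*R^{n-1}.$$

*Proof.* By compactness of $\mathcal X$, there is $R_1=R_1(\mathcal N)\ge R_0$ such that (5.1), with a radius at least $R_1$, implies $\tau_y\varphi\in\mathcal N$ for $|y-x|<\frac12$.

Let $D(x)$ be the distance from $x$ to $\{|\varphi|\le1-\delta_0\}$. Then $D\le R$ on $B_R$. As in (3.5), for large $R$,
$$|B_R\cap\{D<R_1\}|\le C_{R_1}\Theta R^{n-1}\le\tfrac12|B_R|.$$
Vitali's lemma gives points $x_i\in B_R$ with $D_i=D(x_i)\ge R_1$, such that the balls $B_{4D_i}(x_i)\subset B_{5R}$ are disjoint and $\sum D_i^n\ge cR^n$. Hence $\sum D_i^{n-1}\ge cR^{n-1}$. Apply Lemma 5.1 to each ball $B_{D_i}(x_i)$. ∎

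Let $\mathcal S=\{\varphi\in\mathcal X:|\varphi(0)|<1-\delta_0\}$. This set is open and relatively compact in $\mathcal X^*$.

**Theorem 5.3.** *Let $\mathbb P$ be a translation-invariant Radon measure on $\mathcal X^*$, carried by entire solutions. Suppose that*
$$\lim_{\Theta\to\infty}\ \sup_{R\ge1}\ \mathbb P\Big\{\varphi\in\mathcal S:\int_{B_R}W(\varphi)>\Theta R^{n-1}\Big\}=0.\tag{5.4}$$
*Then $\mathbb P$ is carried by the layers.*

*Proof.* Every entire solution other than $\pm1$ has a translate in $\mathcal S$. Indeed, otherwise we may assume $\iota=\inf\varphi\ge1-\delta_0$. The equation gives $\Lambda\iota\ge N(\iota)$, that is, $W'(\iota)\ge0$. Hence $\iota=1$.

Let $\mathcal Y\subset\mathcal X^*$ be the invariant Borel set of entire solutions that are not layers. Suppose $\mathbb P(\mathcal Y)>0$. Countably many translates of $\mathcal Y\cap\mathcal S$ cover $\mathcal Y$, so $a=\mathbb P(\mathcal Y\cap\mathcal S)>0$. By (5.4) we can fix $\Theta$ such that, for all $R\ge1$, the set
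$$\mathcal A_R=\Big\{\varphi\in\mathcal Y\cap\mathcal S:\int_{B_{10R}}W(\varphi)\le\Theta R^{n-1}\Big\}$$
has measure at least $a/2$.

Let $\mathcal N$ be a relatively compact open neighbourhood of $\mathcal K$ in $\mathcal X^*$. By invariance and Fubini's theorem,
$$\int_{\mathcal A_R}|\{y\in B_{5R}:\tau_y\varphi\in\mathcal N\cap\mathcal Y\}|\,d\mathbb P=\int_{\mathcal N\cap\mathcal Y}|\{y\in B_{5R}:\tau_y\varphi\in\mathcal A_R\}|\,d\mathbb P.$$
For large $R$, the left side is at least $c_*R^{n-1}a/2$, by Lemma 5.2 and the invariance of $\mathcal Y$. If the set on the right contains a point $y_0$, then it lies in $B_{10R}(y_0)\cap\{|\varphi|<1-\delta_0\}$. So its measure is at most $C\Theta R^{n-1}$.

Thus $\mathbb P(\mathcal N\cap\mathcal Y)\ge ca/\Theta$, with $c$ independent of $\mathcal N$. Letting $\mathcal N$ decrease to $\mathcal K$ gives $\mathbb P(\mathcal K\cap\mathcal Y)>0$. This is impossible, since $\mathcal K\cap\mathcal Y$ is empty. ∎

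## 6. Proof of Theorem A

### Step 1: the measure of blow-ups

Define measures $\mathbb Q_\varepsilon$ on $\Omega\times\mathcal X^*$ by
$$\int\Phi\,d\mathbb Q_\varepsilon=\frac1\varepsilon\int_\Omega\Phi(x,v^x_\varepsilon)\,dx.$$
The interiors of the compact sets $\mathcal C_{R,\delta}$ cover $\mathcal X^*$. By (3.5), a subsequence of $\mathbb Q_\varepsilon$ therefore converges to a Radon measure $\mathbb Q$. Since $\tau_yv^x_\varepsilon=v_\varepsilon^{x+\varepsilon y}$, the limit is invariant under translations of $\varphi$.

By (3.2) and (2.3), the function $v-G_\varepsilon*N(v)=G_\varepsilon*(N(\bar u)-N(v))$ is $O(\varepsilon^s)$ in $L^2_{\rm loc}(\Omega)$. Since $2s>1$, we get $\int|\varphi(0)-G*N(\varphi)(0)|^2\,d\mathbb Q=0$. By invariance, $\mathbb Q$ is carried by entire solutions.

Fix $\xi\in C_c(\Omega;[0,1])$, and let $\mathbb P$ be the $\varphi$-marginal of $\xi\mathbb Q$. Choose $\zeta=1$ near $\operatorname{spt}\xi$. The set in (5.4) is open. If it contains $v_\varepsilon^x$, with $x\in\operatorname{spt}\xi$ and $\varepsilon$ small, then
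$$m_\varepsilon(x)\ge c/\varepsilon\qquad\text{and}\qquad\mu_\varepsilon(B_{R\varepsilon}(x))>\Theta(R\varepsilon)^{n-1}.$$
By Proposition 4.2(a), its $\mathbb P$-measure is at most $C/\log\Theta$. Theorem 5.3 shows that $\mathbb Q$ is carried by layers.

In the coordinates $(\nu,t)$, the translation $\tau_y$ acts by $t\mapsto t+\nu\cdot y$. Invariance gives $\nu_i\partial_t\mathbb Q=0$ for all $i$, so $\partial_t\mathbb Q=0$. Hence $\mathbb Q=\tilde V(dx,d\nu)\,dt$ for a Radon measure $\tilde V$ on $\Omega\times S^{n-1}$. Let $V$ be the varifold obtained from $\tilde V$ by the map $\nu\mapsto\nu^\perp$.

### Step 2: mean curvature and rectifiability

Call a continuous function $F$ on $\mathcal X$ *controlled* if
$$|F(\varphi)|\le\int\big(e_1[\varphi]+|\nabla\varphi|^2\big)\,dk'$$
for some finite measure $k'\ge0$ with compact support. Put $F_\varepsilon(x)=\varepsilon^{-1}F(v^x_\varepsilon)$ and $\langle F\rangle(\nu)=\int_{\mathbb R}F(w_{\nu,t})\,dt$. For controlled $F$,
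$$\int\xi F_\varepsilon\,dx\to\int\xi(x)\,\langle F\rangle(\nu)\,d\tilde V\qquad\text{for all }\xi\in C_c(\Omega).\tag{6.1}$$
If $F$ has compact support in $\mathcal X^*$, this is the definition of $\mathbb Q$. In general, cut off $F$ outside a large set $\mathcal C_{R,\delta}$. The remainder is uniformly small by (3.6), because $x\notin A_\varepsilon^{R+R',\delta}$ implies $x+\varepsilon y\notin A_\varepsilon^{R,\delta}$ for $|y|\le R'$.

If $\varphi_j\to\varphi$ in $\mathcal X$, then $K[\varphi_j-\varphi](0)\to0$. So $e_1[\varphi](0)$, $|\nabla\varphi(0)|^2$ and $T_1[\varphi](0)$ are controlled. By (6.1), Lemma 3.2 and Lemma 2.1(4),
$$e_\varepsilon[u]\,dx\rightharpoonup\sigma\|V\|,\qquad\varepsilon|\nabla u|^2dx\rightharpoonup\|w'\|_2^2\,\|V\|,\qquad\int T_\varepsilon:DX\to\sigma\,\delta V(X)$$
for all $X\in C^1_c(\Omega;\mathbb R^n)$. Lemma 2.1(2) and Cauchy–Schwarz give
$$\sigma^2|\delta V(X)|^2\le\liminf\mathcal W_\varepsilon(u_\varepsilon)\cdot\|w'\|_2^2\int|X|^2\,d\|V\|.$$
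This proves the assertion about $H_V$.

The measures $m_\varepsilon\,dx$ converge to a positive multiple of $\|V\|$. By Proposition 4.2(b), $\|V\|$ has positive upper $(n-1)$-density almost everywhere. A varifold with this property and locally bounded first variation is rectifiable [Al1, 5.5].

### Step 3: the phases

Fix $0\le q\in C_c(-\frac12,\frac12)$ with $\int q=1$, and put $\Xi(t)=\int_{-1}^tq$. By (6.1), $|\nabla\Xi(v_\varepsilon)|\,dx\rightharpoonup\|V\|$. Since $W(v_\varepsilon)\to0$ in $L^1_{\rm loc}$, compactness in $BV$ gives $\Xi(v_\varepsilon)\to1_E$ along a subsequence, with $|D1_E|\le\|V\|$. Then $v_\varepsilon\to\chi_E$ in $L^1_{\rm loc}(\Omega)$. By (3.2) and the $L^2(\Omega)$ bound, $u_\varepsilon\to\chi_E$ in $L^1(\Omega)$.

### Step 4: integrality

Along a subsequence, $|\operatorname{div}T_\varepsilon|\,dx$ converges to a Radon measure $\mathfrak h$. At $\|V\|$-almost every point, $V$ has a tangent plane with multiplicity $\theta_0\in(0,\infty)$, and $\mathfrak h(\overline B_r)=O(r^{n-1})$ for balls centred there. Take such a point as the origin, with tangent plane $\{x_n=0\}$. We show that $\theta_0\in\mathbb Z$.

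Let $B'_r$ denote balls in $\mathbb R^{n-1}$, and put $Z_r=\overline{B'_r}\times[-r,r]$. Then
$$\int_{Z_r}\big(1-\nu_n^2+1_{\{|x_n|\ge r/4\}}\big)\,d\tilde V=o(r^{n-1}).\tag{6.2}$$
Fix $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-\frac12,\frac12]$, and set
$$\Pi g(y)=\int\chi(x_n/r)\,g(ry,x_n)\,dx_n,\qquad y\in B'_1.$$
Let $F^0(\varphi)=q(\varphi(0))\,|\partial_n\varphi(0)|$, so that $\langle F^0\rangle=|\nu_n|$. Write $T'$ for the upper left $(n-1)\times(n-1)$ block of a matrix $T$. Define
$$\vartheta=\Pi F^0_\varepsilon,\qquad S=\Pi T'_\varepsilon.$$
Let $\varepsilon\to0$ and then $r\to0$. By (6.1), $\vartheta$ stays bounded in $L^1(B'_1)$ and converges weakly, as a measure, to the constant $\theta_0$. We claim that also
$$\operatorname{div}S\to0,\qquad S-\sigma\vartheta I\to0,\qquad\operatorname{dist}(\vartheta,\mathbb Z)\to0\qquad\text{in }L^1(B'_1).\tag{6.3}$$

*The first limit.* Integration by parts in $x_n$ gives
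$$\|\operatorname{div}S\|_1\le r^{2-n}\int_{Z_r}|\operatorname{div}T_\varepsilon|+Cr^{1-n}\int_{Z_r\cap\{|x_n|\ge r/2\}}m_\varepsilon.$$
Both terms vanish in the iterated limit.

*The second limit.* Put
$$F(\varphi)=T_1'[\varphi](0)-\sigma F^0(\varphi)I,\qquad F^\ell(\varphi)=\frac1{2\ell}\int_{-\ell}^\ell F(\tau_{he_n}\varphi)\,dh.$$
For fixed $r$ and $\ell$ we have $\|\Pi(F_\varepsilon-F^\ell_\varepsilon)\|_1=O(\varepsilon)$, and $|F^\ell|$ is controlled. By Lemma 3.2 and (6.1),
$$\limsup_{\varepsilon\to0}\|S-\sigma\vartheta I\|_1\le r^{1-n}\int_{Z_r}\langle|F^\ell|\rangle\,d\tilde V.$$
The integrand is bounded uniformly in $\ell$. If $\nu_n\ne0$, it is the $L^1(\mathbb R)$ norm of a moving average of $t\mapsto F(w_{\nu,t})$ over intervals of length $2\ell|\nu_n|$. As $\ell\to\infty$, it therefore tends to
$$|\langle F\rangle|=\sigma\big|(1-|\nu_n|)I-\nu'\otimes\nu'\big|\le C(1-\nu_n^2),\qquad\nu=(\nu',\nu_n).$$
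If $\nu_n=0$, the bound $C(1-\nu_n^2)$ is trivial. Now use (6.2).

*The third limit.* Let $\mathcal U$ be the open set of $\varphi\in\mathcal X$ such that $\partial_n\varphi\ne0$ on $[-\ell,\ell]e_n$, and the two values $\varphi(\pm\ell e_n)$ have opposite signs and modulus greater than $\frac12$. Fix $\ell$ so large that $\mathcal U$ contains every layer with $|\nu_n|\ge\frac12$ and $|w(t)|\le\frac12$.

On a vertical line, consider the components of $\{|v_\varepsilon|<\frac12\}$. Suppose one contains a point $x$ with $v_\varepsilon^x\in\mathcal U$ and $|x_n|<r/4$. For small $\varepsilon$, that component is a monotone crossing and contributes exactly $1$ to $\vartheta$. Hence
$$\|\operatorname{dist}(\vartheta,\mathbb Z)\|_1\le r^{1-n}\int F^0(\varphi)\,1_{Z_r}(x)\,1\{\varphi\notin\mathcal U\text{ or }|x_n|\ge r/4\}\,d\mathbb Q_\varepsilon.$$
The integrand is upper semicontinuous with compact support. So the upper limit as $\varepsilon\to0$ is at most
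$$r^{1-n}\,\tilde V\{x\in Z_r:\ |\nu_n|\le\tfrac12\text{ or }|x_n|\ge r/4\},$$
which tends to $0$ by (6.2). This proves (6.3).

*Conclusion.* Choose a diagonal sequence $(\vartheta_j,S_j)$ along which all these limits hold. Then $P_j=\vartheta_jI-S_j/\sigma\to0$ in $L^1$. For $\xi\in C_c^\infty(B'_1)$,
$$\nabla\big(\xi(\vartheta_j-\theta_0)\big)=\operatorname{div}(\xi P_j)+g_j,$$
where $g_j=(\vartheta_j-\theta_0)\nabla\xi-P_j\nabla\xi+\sigma^{-1}\xi\operatorname{div}S_j$. The $g_j$ have a common compact support, are bounded in $L^1$, and tend to $0$ weakly as measures. Therefore
$$\xi(\vartheta_j-\theta_0)=\Delta^{-1}\operatorname{div}\operatorname{div}(\xi P_j)+\Delta^{-1}\operatorname{div}g_j.$$
The last term is a convolution of $g_j$ with a locally integrable kernel, so it tends to $0$ in $L^1_{\rm loc}$. The other term on the right tends to $0$ in measure, by the weak $(1,1)$ Calderón–Zygmund inequality applied to mollifications. Thus $\vartheta_j\to\theta_0$ locally in measure. The third limit in (6.3) gives $\theta_0\in\mathbb Z$. Theorem A is proved. ∎

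## 7. Proof of Theorem B

### Lower bound

Pass to a subsequence that realizes the lower limit, which we may assume to be finite, and apply Theorem A.

We use Menne's theorem [Me, Theorem 4.8]: an integral varifold with locally bounded first variation is covered, up to a null set, by countably many $C^2$ submanifolds, and on each of them $H_V$ agrees almost everywhere with the classical mean curvature vector. Two $C^2$ hypersurfaces have the same mean curvature vector almost everywhere on their intersection. Hence $|H_V|=|H|$ almost everywhere on $\partial E\cap\Omega$. Since $\|V\|\ge|D1_E|$, this proves (i) and the lower bound in (ii).

### Upper bound

Let $d_E$ be the signed distance to $\partial E$, positive in $E$. On $\partial E$ put $\nu=\nabla d_E$ and $H=-\Delta d_E$, and extend $H$ to a bounded continuous function on $\mathbb R^n$. Let $\beta\in C^2(\mathbb R^n)$ be a $1$-Lipschitz truncation of $d_E$. It equals $d_E$ near $\partial E$, has the sign of $d_E$, and is locally constant outside a tubular neighbourhood. Put
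$$u^0=w(\beta/\varepsilon),\qquad f^0=L_\varepsilon u^0+W'(u^0).$$

**The residual.** Lemma 2.2, with $R=1/\varepsilon$, gives $|f^0|\le C\varepsilon$ on $\mathbb R^n$. Moreover, for $y\in\partial E$ and $x\in\mathbb R^n$,
$$\varepsilon^{-1}f^0(y+\varepsilon x)\to H(y)\,a(\nu(y)\cdot x),\tag{7.1}$$
where $a=w'$ if $s=1$, and otherwise
$$a(t)=\frac{\gamma_{n,s}}2\int_{\mathbb R^n}\frac{w'(t+h_n)\,h_1^2}{|h|^{n+2s}}\,dh=\frac{\gamma_{1,s}}{2(2s-1)}\int_{\mathbb R}\frac{w'(t+r)}{|r|^{2s-1}}\,dr.$$
To see this, apply Taylor's formula on each dyadic shell in (2.6), and use $D^2d_E\,\nu=0$. The bound (2.7) allows us to sum the limits. The second formula for $a$ follows by integrating out $h_1,\dots,h_{n-1}$.

The function $a$ is bounded. Writing $(w(y)-w(x))^2=\iint_{[x,y]^2}w'\otimes w'$ and using Fubini's theorem and Lemma 2.1(4), we find
$$\int a\,w'=2s\int K[w]=\sigma.\tag{7.2}$$

**The correction.** Let $\lambda=W''(\pm1)$. The kernel of $(L+\lambda)^{-1}$ satisfies the analogue of (2.3). Fix $\psi_1\in C_c^\infty(\mathbb R)$ and put $g=(L+\lambda)\psi_1$. Define
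$$\phi_\varepsilon=(L_\varepsilon+\lambda)^{-1}\big(H\,g(\beta/\varepsilon)-\varepsilon^{-1}f^0\big),\qquad u_\varepsilon=u^0+\varepsilon\phi_\varepsilon.$$
Then $|\phi_\varepsilon|+\varepsilon|\nabla\phi_\varepsilon|+|L_\varepsilon\phi_\varepsilon|\le C$. So $u_\varepsilon$ is admissible for small $\varepsilon$, and it converges to $\chi_E$ in $L^1_{\rm loc}(\mathbb R^n)$. By (7.1) and dominated convergence,
$$\phi_\varepsilon(y+\varepsilon x)\to H(y)\,(\psi_0+\psi_1)(\nu(y)\cdot x),\qquad\psi_0=-(L+\lambda)^{-1}a.$$
By construction, uniformly on $\mathbb R^n$,
$$\varepsilon^{-1}\big(L_\varepsilon u_\varepsilon+W'(u_\varepsilon)\big)=H\,g(\beta/\varepsilon)+\big(W''(u^0)-\lambda\big)\phi_\varepsilon+O(\varepsilon).$$
The first two terms on the right are $O((1+|\beta|/\varepsilon)^{-2s})$. We use the coordinates $y+\varepsilon t\,\nu(y)$ near $\partial E$, dominated convergence, and $\mathcal H^{n-1}(\partial E\cap\partial\Omega)=0$. This gives
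$$\mathcal W_\varepsilon(u_\varepsilon)\to\|\varrho_0+\mathcal L\psi_1\|^2_{L^2(\mathbb R)}\int_{\partial E\cap\Omega}H^2,\tag{7.3}$$
where $\mathcal L=L+W''(w)$ and $\varrho_0=(W''(w)-\lambda)\psi_0\in L^2(\mathbb R)$.

By (2.2), $e_\varepsilon[u_\varepsilon]\le C\varepsilon^{-1}(1+|\beta|/\varepsilon)^{-2s}+C\varepsilon$. The same argument shows that $e_\varepsilon[u_\varepsilon]\,dx\rightharpoonup\sigma\mathcal H^{n-1}|_{\partial E}$ locally in $\mathbb R^n$. For every bounded open $\Omega'\supset\overline\Omega$,
$$\int_\Omega e_\varepsilon[u_\varepsilon]\le\mathcal F_\varepsilon(u_\varepsilon)\le\int_{\Omega'}e_\varepsilon[u_\varepsilon]+C_{\Omega'}\varepsilon^{2s-1}.$$
Hence $\mathcal F_\varepsilon(u_\varepsilon)\to\sigma\mathcal H^{n-1}(\partial E\cap\Omega)$.

**Optimization.** We claim that the orthogonal complement of $\mathcal LC_c^\infty(\mathbb R)$ in $L^2(\mathbb R)$ is spanned by $w'$. It contains $w'$, since $\mathcal Lw'=0$. Any element $\phi$ of it satisfies $\phi=G*(c\phi)$ in one dimension, where $c=\Lambda-W''(w)>0$. Hence $|\phi|\le G*(c|\phi|)$. The two sides have the same integral against $cw'$, so they are equal. Since $G>0$, the function $\phi$ has one sign. In particular $\phi\perp w'$ forces $\phi=0$, which proves the claim.

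By (7.2),
$$\int\varrho_0w'=-\int\psi_0\,(L+\lambda)w'=\int a\,w'=\sigma.$$
Therefore
$$\inf_{\psi_1}\|\varrho_0+\mathcal L\psi_1\|_2^2=\sigma^2/\|w'\|_2^2=\kappa.$$
A diagonal argument in (7.3) completes the proof. Mollifying at a sufficiently small scale for each $\varepsilon$ makes the recovery sequence smooth. ∎

For $\frac34<s<1$, the uncorrected functions $u^0$ used in [CFI] give the constant $\|a\|_2^2$. The function $a$ decays like $|t|^{1-2s}$, so it is not proportional to $w'$. By (7.2) and Cauchy–Schwarz, $\|a\|_2^2>\kappa$.

## 8. Proof of Theorem C

Let $m_\varepsilon$ be the energy density. Define $T_\varepsilon$ by (2.5), with $p=W(u)/\varepsilon$ and $B=\varepsilon\,Du^TDu$. Then $\operatorname{div}T_\varepsilon=0$, so (H1) holds. Lemma 2.1(3) also holds.

Interior estimates give $\varepsilon|Du|\le C$ locally. There are two possibilities on a ball $B_\varepsilon(x)$. If $u$ stays within a fixed small distance of one well $a$, then $\varepsilon^2|\Delta(u-a)|\le C|u-a|$, and linear interior estimates apply. Otherwise, the Lipschitz bound shows that the mean of $W(u)$ on $B_{2\varepsilon}(x)$ is at least $c$. In both cases
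$$m_\varepsilon\le k_\varepsilon*p\quad\text{locally},\qquad k=C\,1_{B_2}.\tag{8.1}$$
This gives (H2), as in Proposition 3.4.

Let $d$ be the distance to the wells. Let $\chi$ be a cutoff with small support that equals $1$ near $0$. For small $\delta$ put
$$\hat g(y)=\delta\sum_{W(a)=0}\chi(y-a)\sqrt{\delta^2+|y-a|^2}.$$
Then $D^2\hat g\ge-C\delta I$ and $D\hat g\cdot DW\ge cW1_{\{d\le\delta\}}-C\delta W$. The equation gives
$$\varepsilon\,\Delta\hat g(u)\ge c\,p\,1_{\{d(u)\le\delta\}}-C\delta\,m_\varepsilon.$$
Testing with a cutoff, we get $\limsup\int_{U\cap\{d(u)\le\delta\}}p\le C\delta$. Together with (8.1) and the argument for (3.5), this proves (H3) for the sets
$$A_\varepsilon=\Big\{x\in\operatorname{spt}\zeta:\max_{\overline B_{2\varepsilon}(x)}d(u)\ge\delta\Big\}.$$

Let $\mu$ and $T$ be weak limits of $m_\varepsilon\,dx$ and $T_\varepsilon\,dx$. By Proposition 4.2(b), $\mu$ has positive upper $(n-1)$-density almost everywhere. We have $\operatorname{div}T=0$ and $|T|\le C\mu$. By (8.1) and Lemma 2.1(3), $\int\xi\,d\mu\le C\lambda_2(\int\xi\,dT)$ for all $0\le\xi\in C_c(\Omega)$. Hence $\lambda_2(dT/d\mu)\ge c$ almost everywhere, and $|T|$ is comparable to $\mu$.

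We conclude with the criterion of [ADHR, §3]. If a matrix-valued measure $T$ has a measure as its divergence, and $dT/d|T|$ has rank at least $\ell$ almost everywhere, then the restriction of $|T|$ to the set of positive upper $\ell$-density is an $\ell$-rectifiable measure. Apply this with $\ell=n-1$. ∎
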